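# The Li–Yau inequality under nonnegative Ollivier curvature: a counterexample and the sharp logarithmic correction

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\delta>0$ we construct a bounded-degree graph with conductances in $[1,1+\delta]$ and nonnegative Ollivier curvature on which the Li–Yau inequality, volume doubling, the elliptic and parabolic Harnack inequalities and diffusivity all fail. We then prove that nonnegative Ollivier curvature does imply a Li–Yau inequality with right-hand side $C\log(2+t)/t$. The example shows that this right-hand side is optimal. One ingredient is a curvature-free concavity theorem for the logarithm of the heat kernel.

## 1. Introduction

Let $P$ be an irreducible Markov kernel on a countable set $V$, reversible with respect to a measure $m$. Write $x\sim y$ if $x\ne y$ and $P(x,y)>0$, and let $d$ be the graph distance. We assume that for some $\alpha\in(0,1)$,
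$$P(x,y)\ge\alpha\quad(x\sim y),\qquad m(x)\ge\alpha\, m(y)\quad(x,y\in V).\tag{H}$$
This covers lazy and non-lazy random walks on bounded-degree graphs with conductances bounded above and below. The condition on $m$ excludes trivial counterexamples such as the biased walk on $\mathbb Z$.

Put $L=P-I$ and $P_t=e^{tL}$. Let $X_t$ be the associated chain, with transition probabilities $P_t(x,y)$. As in [DKZ, KZ], the discrete squared gradient is
$$\Psi(v)(x)=\sum_yP(x,y)\,\Upsilon\big(v(y)-v(x)\big),\qquad \Upsilon(z)=e^z-1-z.$$
The chain has *nonnegative Ollivier curvature* [O] if, for all $x\sim y$, the measures $P(x,\cdot)$ and $P(y,\cdot)$ have a coupling $(X,Y)$ with $\mathbb E\,d(X,Y)\le1$. It has *nonnegative sectional curvature* if one can achieve $d(X,Y)\le1$ almost surely. Both properties pass to lazy versions of $P$.

### Known results

A central question in discrete geometric analysis is which curvature conditions yield the theory of Li and Yau [LY].

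* Li–Yau inequalities were first obtained under nonlinear conditions designed for that purpose [B+, M1, DKZ]. Kräss and Zacher [KZ] extended this approach to reaction–diffusion systems.
* For the Bakry–Émery condition $CD(0,\infty)$ the question was recently settled positively. Guo, Huang and Huang [GHH] proved volume doubling and the Poincaré inequality on bounded-degree graphs. Ding, Liu and Zhou [DLZ] proved doubling, the parabolic Harnack inequality and a Li–Yau inequality with right-hand side $C/t$, in exactly the class (H).
* On strongly local Dirichlet spaces, Baudoin and Yang [BY] showed that the Li–Yau inequality is equivalent to doubling together with $\|\nabla P_tf\|_\infty\le Ct^{-1/2}\|f\|_\infty$.
* Under nonnegative Ollivier curvature this smoothing estimate holds [M2, MS]. Hutchcroft and Münch [HM] and Zhou [Z] proved subexponential growth and near-diffusive displacement. Polynomial growth and diffusivity were conjectured for bounded-degree graphs in [HM, Conjecture 5.1], and polynomial growth has just been proved [PG1, PG2].

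To my knowledge, doubling, the parabolic Harnack inequality and the Li–Yau inequality had been neither proved nor disproved under nonnegative Ollivier curvature. We settle all three in the class (H).

### New results

**Theorem A.** *For every $\delta>0$ there is a connected simple graph of bounded degree and at most quadratic growth, with conductances in $[1,1+\delta]$, whose random walk has nonnegative sectional curvature and the following properties. There are $c>0$, vertices $o,z_k$ and numbers $r_k,t_k\to\infty$ such that:*

1. *$|B(o,2r_k)|\ge r_k^{c}\,|B(o,r_k)|$;*
2. *some positive function $f$, harmonic on $B(z_k,r_k)$, satisfies $\max f\ge r_k^c\min f$ on $B(z_k,r_k/2)$;*
3. *$\mathbb E_o\,d(o,X_{t_k})\ge c\sqrt{t_k\log t_k}$;*
4. *some bounded positive solution of $\partial_tu=Lu$ on $(0,\infty)\times V$ satisfies $-\partial_t\log u(t_k,z_k)\ge c\,(\log t_k)/t_k$.*

Thus Ollivier curvature behaves differently from Bakry–Émery curvature on large scales. By (1) and [GHH], this graph is not even quasi-isometric to a bounded-degree graph satisfying $CD(0,\infty)$.

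**Theorem B.** *Assume (H) and nonnegative Ollivier curvature. There are $c,C,\gamma>0$, depending only on $\alpha$, such that every positive solution of $\partial_tu=Lu$ on $(0,\infty)\times V$ satisfies*
$$\frac{c}{\log^{\gamma}(2+t)}\,\Psi(\log u)-\partial_t\log u\le \frac{C\log(2+t)}{t}.\tag{1.1}$$
*Consequently, for $0<t_1<t_2$ and $\Lambda=\log(2+t_2)$,*
$$u(t_1,x)\le u(t_2,y)\Big(\frac{t_2}{t_1}\Big)^{C\Lambda}\exp\Big(\frac{C\Lambda^\gamma d(x,y)^2}{t_2-t_1}\Big).\tag{1.2}$$
*Moreover, $\mathbb E_x\,d(x,X_t)\le C\sqrt{t\log(2+t)}$.*

By Theorem A, the right-hand side of (1.1) has the optimal order, even if the gradient term is dropped. The displacement bound is also optimal.

The usual maximum-principle proof of the Li–Yau inequality needs a Bochner inequality, which is not available here. We use the following result instead. It requires neither (H) nor curvature.

**Theorem C.** *For any irreducible reversible $P$ and any $x,y\in V$, the function $h(t)=-\log\sqrt{P_t(x,y)P_t(y,x)}$ satisfies*
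$$t^2h''+th'\le h.\tag{1.3}$$
*Equivalently, $t\,h(t)$ is a concave function of $t^2$.*

The Gaussian exponent $d^2/4t$ gives equality in (1.3).

**What remains open.** The degree bound in Theorem A depends on $\delta$. The exactly unweighted case, and with it the diffusivity conjecture of [HM] as stated, is not decided here. Theorem A shows that no argument valid throughout the class (H) can prove that conjecture. I also do not know whether the factor $\log^{-\gamma}(2+t)$ in (1.1) is necessary.

### A standard upper bound

We use Davies' estimate [D]. With $d=d(x,y)$,
$$P_t(x,y)\le\alpha^{-1/2}\exp\big(-\tfrac d2\operatorname{arsinh}(d/t)\big).\tag{1.4}$$
Indeed, conjugating $L$ by $e^{\theta d(x,\cdot)}$ gives an operator on $\ell^2(m)$ whose quadratic form is at most $(\cosh\theta-1)\|\cdot\|^2$. Hence $P_t(x,y)\le\alpha^{-1/2}e^{t(\cosh\theta-1)-\theta d}$. Now take $\sinh\theta=d/t$ and use $\cosh\theta-1\le\frac\theta2\sinh\theta$.

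## 2. Proof of Theorem A

The graph is a thin horn whose width grows exponentially over long stretches. The walk on each cross-section is slightly contracting, and this contraction absorbs the errors caused by the widening.

Fix a small $\eta>0$, and then an integer $n_0$ that is large in terms of $\eta$. Constants in $O(\cdot)$ are absolute, while $c_\eta,C_\eta$ depend only on $\eta$. For a nearest-neighbour kernel $K$ between integer intervals, write $K^\pm(y)=K(y,y\pm1)$. This is zero if the target does not exist.

### Step 1. The horizontal chain

Let $R_0=n_0^{10}$ and $R_{k+1}=R_k^2$. Define $M$ on $[R_0,\infty)$ by $M(R_k)=R_k^{1/10}$, with $\log M$ affine on each $[R_k,R_{k+1}]$. Then $\log M$ is increasing and concave. With $R=R_{k+1}$, its slope $b$ on $[R_k,R]$ satisfies
$$\frac{\log R}{20R}\le b\le\frac{\log R}{10R}\le R^{-9/10}.\tag{2.1}$$
It follows that $M(x+1)-M(x)\le M(x+1)^{-8}$ for integers $x\ge R_0$. Put $n(x)=\lfloor M(x)\rfloor$. For each $n\ge n_0$, the integer interval $I_n=\{x:n(x)=n\}$ has at least $n^8-1$ points. Let $\theta(x)$ increase affinely from $\eta$ to $1$ on each $I_n$. Its increments on $I_n$ are at most $2n^{-8}$.

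Give each pair of integers $x,x'\ge R_0$ with $|x-x'|\le1$ the conductance $M(\max(x,x'))$. Let $p$ be the resulting walk, and put $\rho_x=M(x+1)/M(x)$. Then
$$p^+(x)=\frac{\rho_x}{2+\rho_x},\qquad p^-(x)=\frac1{2+\rho_x}\qquad(x>R_0),$$
while $p^+(R_0)=\rho_{R_0}/(1+\rho_{R_0})$ and $p^-(R_0)=0$. So $p^+$ is nonincreasing and $p^-$ is nondecreasing.

### Step 2. The columns

For $n\ge n_0$ and $\theta\in[\eta,1]$, set
$$\nu(y)=\frac y{y+1}\quad(1\le y<n),\qquad\nu(n)=\frac{\theta n}{n+1},\qquad \nu(0)=\nu(n+1)=0.$$
Define a symmetric tridiagonal $n\times n$ matrix by $W_{n,\theta}(y,y')=\nu(y)\nu(y')$ for $|y-y'|\le1$, with one exception:
$$W_{n,\theta}(n-1,n-1)=\nu(n-1)^2-(2-\theta/\eta)_+\big(2\nu(n-1)\nu(n)+\nu(n)^2\big).$$
The correction is $O(\eta)$ and vanishes for $\theta\ge2\eta$. The nonzero entries lie in $[c_\eta,1]$, are $C_\eta$-Lipschitz in $\theta$, and sum to $3n+O(\log n)$.

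Let $K=K_{n,\theta}$ be the Markov kernel obtained by normalising the rows. We claim that
$$K^+(y)-K^+(y+1)\ge c_\eta n^{-3},\qquad K^-(y+1)-K^-(y)\ge c_\eta n^{-3}\qquad(1\le y<n).\tag{2.2}$$
First ignore the correction. With $r_y=\nu(y+1)/\nu(y)$ and $s_y=\nu(y-1)/\nu(y)$,
$$K^+(y)=\frac{r_y}{1+r_y+s_y},\qquad K^-(y)=\frac{s_y}{1+r_y+s_y}.$$
We have $r_y=1+1/(y(y+2))$ for $y\le n-2$. For $y=n-1$ this expression is multiplied by $\theta$, and $r_n=0$. Thus at each step $r_y$ decreases and $s_y$ increases by at least $c_\eta n^{-3}$, and both stay in $[0,C_\eta]$. This gives (2.2).

The correction only multiplies $K^\pm(n-1)$ by a factor in $[1,1+O(\eta)]$. When it is present,
$$K^+(n-2)\ge\tfrac13,\quad K^+(n-1)=O(\eta),\quad K^-(n-1)\le\tfrac12+O(\eta),\quad K^-(n)=1-O(\eta).$$
So (2.2) still holds.

### Step 3. Joining the columns

Let $J_{x,x}$ be $W_{n(x),\theta(x)}$ divided by its total mass, and let $\pi_x$ be its vector of row sums. We now define a coupling $J_{x,x+1}$ of $\pi_x$ and $\pi_{x+1}$, and let $J_{x+1,x}$ be its transpose.

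*Suppose $x,x+1\in I_n$.* Put $e(y)=\sum_{j\le y}(\pi_x(j)-\pi_{x+1}(j))$. Starting from $J_{x,x}$, move the signed mass $e(y)$ from entry $(y,y)$ to entry $(y,y+1)$, for each $y<n$. The new marginals are $\pi_x$ and $\pi_{x+1}$. Since $|e(y)|\le C_\eta n^{-8}$, each entry changes by a relative amount at most $C_\eta n^{-7}$.

*Suppose $x\in I_{n-1}$ and $x+1\in I_n$.* Use the function $\nu$ belonging to $(n,\eta)$, and put $\sigma=\nu(n-1)\nu(n)+\nu(n)^2$. Starting from $W_{n-1,1}$, move the mass $\sigma$ from entry $(n-1,n-1)$ to a new entry $(n-1,n)$. The row sums are those of $W_{n-1,1}$. By the choice of the correction, the column sums are those of $W_{n,\eta}$. Divide by the total mass to get $J_{x,x+1}$.

On $V_0=\{(x,y)\in\mathbb Z^2:x\ge R_0,\ 1\le y\le n(x)\}$ define symmetric conductances
$$w\big((x,y),(x',y')\big)=M(\max(x,x'))\,J_{x,x'}(y,y')\qquad(|x-x'|\le1).$$
They are positive exactly when $\|z-z'\|_\infty\le1$. For $z=(x,y)$, let $\nu(z)$ be the value $\nu(y)$ in column $x$. As $M(x)=n(x)+O(1)$ and $n_0$ is large,
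$$w(z,z')=\tfrac13(1+O(\eta))\,\nu(z)\nu(z')\qquad(\|z-z'\|_\infty\le1).\tag{2.3}$$
The walk on $V_0$ has transition probabilities $p(x,x')T_{x,x'}(y,y')$, where $T_{x,x'}(y,y')=J_{x,x'}(y,y')/\pi_x(y)$.

### Step 4. Curvature

Let $T=T_{x_1,x_1'}$ and $\tilde T=T_{x_2,x_2'}$, where $|x_1-x_2|\le1$. We claim that, whenever the rows concerned exist,
$$T^+(y)\ge\tilde T^+(y+1),\qquad T^-(y)\le\tilde T^-(y+1),\qquad T^+(y)+\tilde T^-(y)\le1.\tag{2.4}$$
At most four consecutive columns are involved.

If they all lie in one $I_n$, both kernels are entrywise within $C_\eta n^{-7}$ of a single $K_{n,\theta}$. Then (2.4) follows from (2.2) and $K_{n,\theta}(y,y)\ge c_\eta$.

Otherwise they lie around a transition from $I_{n-1}$ to $I_n$. Each of $T,\tilde T$ is then within $C_\eta n^{-7}$ of one of four kernels: $K_{n-1,1}$, $K_{n,\eta}$, and the forward and backward kernels across the transition. These four kernels have the following properties.

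* In rows $y\le n-2$ they all agree with $K_{n-1,1}$, and $K^+_{n-1,1}(n-2)\ge\frac13$.
* In row $n-1$ the upward probability is $O(\eta)$. The downward probability lies between $K^-_{n-1,1}(n-1)$ and $\frac12+O(\eta)$.
* In row $n$, when it exists, the downward probability is $1-O(\eta)$. The upward probability is exactly zero, also for $T$ and $\tilde T$.

Together with (2.2) for $K_{n-1,1}$ and the lower bound on its diagonal, these facts prove (2.4).

Now let $U,U'$ be independent and uniform on $[0,1]$. Move every vertex $(x,y)$ by the following rule.

* The horizontal step is $+1$ if $U<p^+(x)$, is $-1$ if $U>1-p^-(x)$, and is $0$ otherwise. Call the new column $x'$.
* The vertical step is determined in the same way from $U'$ and $T^\pm_{x,x'}(y)$.

Consider two adjacent vertices. If they differ by one in some coordinate, the one with the smaller coordinate takes a step at least as large as the other. This follows from the monotonicity of $p^\pm$ and the first two inequalities in (2.4). So the new difference has absolute value at most one.

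If their first coordinates agree, these stay equal. If their second coordinates agree, the third inequality in (2.4) excludes opposite vertical steps. Hence the two images are always equal or adjacent.

### Step 5. Nearly constant conductances

Replace each $z\in V_0$ by $N_z=\lceil\nu(z)/\eta^2\rceil$ copies. For adjacent $z,z'$, join every copy of $z$ to every copy of $z'$ with conductance $w(z,z')/(N_zN_{z'})$. Join distinct copies of $z$ with conductance $w(z,z)/(N_z(N_z-1))$.

This gives a connected simple graph of bounded degree and at most quadratic growth. By (2.3) and $\nu\ge\eta/2$, all its conductances equal $\frac13\eta^4(1+O(\eta))$. For small $\eta$, they lie in $[1,1+\delta]$ after rescaling.

The new walk projects to the walk on $V_0$. Two vertices are at distance at most one exactly when their projections are. So the coupling of Step 4 lifts, and the sectional curvature is nonnegative.

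### Step 6. The four properties

Let $\xi$ denote the horizontal coordinate, a 1-Lipschitz function on the graph. Take $k$ large, with $R=R_{k+1}$ and $b$ as in (2.1). Let $o$ lie over $(R_0,1)$ and $z_k$ over $(\lfloor R/2\rfloor,1)$. Set
$$r_k=R/3,\qquad t_k=\varepsilon R^2/\log R,$$
where $\varepsilon>0$ is a small constant fixed in (4).

*(1)* Column $x$ has a number of vertices comparable to $M(x)$. Also $B(o,r_k)\subset\{\xi\le2R/5\}$ and $B(o,2r_k)\supset\{R/2\le\xi\le3R/5\}$. So the ratio of volumes is at least $c\,e^{bR/10}\ge cR^{1/200}$.

*(2)* On $\{R_k<\xi<R\}$, which contains $B(z_k,r_k)$, we have $p^+=e^b/(2+e^b)$ and $p^-=1/(2+e^b)$. Hence $e^{-b\xi}$ is harmonic there. On $B(z_k,r_k/2)$, its maximum is at least $e^{b(R/3-2)}\ge R^{1/61}$ times its minimum.

*(3)* We have $L\xi\ge0$ everywhere and $L\xi\ge b/4$ on $\{\xi<R\}$. By Markov's inequality, $F(t)=\mathbb E_o(\xi(X_t)-R_0)$ satisfies
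$$F'\ge\frac b4\Big(1-\frac F{R-R_0}\Big).$$
Therefore $F(t_k)\ge(R-R_0)(1-e^{-\varepsilon/80})\ge c\sqrt{t_k\log t_k}$.

*(4)* Let $f=e^{-b(\xi-\xi(z_k))/2}$ and $u=P_tf$. On $B(z_k,r_k)$ we have $f\ge1/R$ and
$$Lf=-\lambda f,\qquad\lambda=\frac{(e^{b/2}-1)^2}{2+e^b}\ge\frac{b^2}{16}.$$
Everywhere $0<f\le R$, so $|Lf+\lambda f|\le3R$. By (1.4) and quadratic growth, we can fix $\varepsilon$ so that $P_{t_k}(z_k,B(z_k,r_k)^c)\le R^{-10}$ for all large $k$.

At $(t_k,z_k)$ we then have $u\ge1/(2R)$ and
$$|\partial_tu+\lambda u|=|P_t(Lf+\lambda f)|\le3R^{-9}.$$
Thus $-\partial_t\log u\ge\lambda-6R^{-8}\ge c\,(\log t_k)/t_k$. ∎

## 3. Proof of Theorem C

Let $Q$ be a finite, symmetric, negative semidefinite matrix with nonnegative off-diagonal entries. Let $f,g$ be strictly positive unit vectors. Put $k(z)=\langle g,e^{zQ}f\rangle$ and $h=-\log k$. We first prove (1.3) for this $h$. Rescaling $Q$, we may take $t=1$. Below, $k,h,h',h''$ without arguments are evaluated at $1$.

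For $0\le s\le1$, set
$$v=e^{sQ}f,\qquad u=e^{(1-s)Q}g,\qquad\rho=\frac{uv}k,\qquad j_{ab}=\frac{v_aQ_{ab}u_b}k\quad(a\ne b).$$
Then $\rho$ is a probability vector, and $\partial_s\rho_a=\sum_{b\neq a}(j_{ba}-j_{ab})$. Sums over $a<b$ below run over pairs with $Q_{ab}>0$. Define
$$E=\int_0^1\sum_{a<b}(j_{ab}-j_{ba})\log\frac{j_{ab}}{j_{ba}}\,ds.$$
We show that $2h''\le E\le2h-2h'$.

*Upper bound for $E$.* Put $\psi=\log(u/v)$. The integrand of $E$ equals $\sum_a\psi_a\,\partial_s\rho_a$. Also $\sum_a\rho_a\,\partial_s\psi_a=-2\langle u,Qv\rangle/k=2h'$. Hence
$$E=\Big[\sum_a\rho_a\psi_a\Big]_{s=0}^{s=1}-2h'.$$
At $s=1$ we have $\psi=h+\log(g^2/\rho)$, and at $s=0$ we have $-\psi=h+\log(f^2/\rho)$. Jensen's inequality gives $E\le2h-2h'$.

*Lower bound for $E$.* For small real $\varepsilon$, put
$$G=\frac{e^{s(1+i\varepsilon)Q}f}{v},\qquad N(s)=\sum_a\rho_a|G_a|^2.$$
Then $N(0)=1$, and $G=1+O(\varepsilon)$ uniformly. When we differentiate $N$, the diagonal entries of $Q$ cancel, and
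$$\begin{aligned}N'&=\sum_{a\ne b}\Big(2j_{ba}\operatorname{Re}\big((1+i\varepsilon)\overline{G_a}G_b\big)-(j_{ab}+j_{ba})|G_a|^2\Big)\\&=\sum_{a<b}\Big(-(j_{ab}+j_{ba})|G_a-G_b|^2+2\varepsilon(j_{ab}-j_{ba})\operatorname{Im}(\overline{G_a}G_b)\Big).\end{aligned}$$
Since $|\operatorname{Im}(\overline{G_a}G_b)|\le|G_a||G_a-G_b|$, completing the square gives
$$N'\le\varepsilon^2(1+O(\varepsilon))\sum_{a<b}\frac{(j_{ab}-j_{ba})^2}{j_{ab}+j_{ba}}.$$
Now use $(p-q)^2/(p+q)\le\frac12(p-q)\log(p/q)$ to obtain
$$N(1)\le1+\tfrac12\varepsilon^2E+O(|\varepsilon|^3).$$
On the other hand, by Cauchy–Schwarz at $s=1$,
$$N(1)\ge\Big|\sum_a\rho_aG_a\Big|^2=\frac{|k(1+i\varepsilon)|^2}{k^2}=1+\varepsilon^2h''+O(\varepsilon^4).$$
Thus $h''\le E/2\le h-h'$, as required.

To deduce the theorem, let $Q$ run through the finite principal submatrices of $S-I$, where $S(a,b)=\sqrt{m(a)/m(b)}\,P(a,b)$. Let $f\to\mathbf 1_x$ and $g\to\mathbf 1_y$, and then exhaust $V$. As $S$ has nonnegative entries and norm at most one, the entire functions $k$ converge locally uniformly to $e^{z(S-I)}(x,y)$. At $z=t>0$ this equals $\sqrt{P_t(x,y)P_t(y,x)}>0$. So (1.3) passes to the limit. ∎

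A nonnegative concave function $\phi$ on $(0,\infty)$ is nondecreasing, and $\phi(s)/s$ is nonincreasing. Hence any $h\ge0$ satisfying (1.3) on $(0,\infty)$ also satisfies
$$t\,h(t)\text{ is nondecreasing},\qquad|t\,h'(t)|\le h(t).\tag{3.1}$$
For the heat kernel, the one-sided bound $th'\le h$ is the continuous-time form of a theorem of Sağlam [S].

## 4. Smoothing of the logarithm

From now on we assume (H) and nonnegative Ollivier curvature. Constants depend only on $\alpha$. Write $S_tv=\log P_te^v$; this is a nonlinear semigroup.

We begin with a known coupling; compare [M2, MS].

**Lemma 4.1.** *There is a Markov coupling $(X_t,Y_t)$ of two $L$-chains, with total jump rate at most $2$, whose coordinates stay together after their meeting time $\tau$. The distance $D=d(X,Y)$ has nonpositive drift and jumps of size at most $2$. Before $\tau$, downward jumps of $D$ occur at rate at least $\alpha$.*

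*Proof.* By the triangle inequality for the Wasserstein distance, $P(x,\cdot)$ and $P(y,\cdot)$ have a coupling with expected distance at most $d(x,y)$. Use its probabilities as jump rates from $(x,y)$.

For $x\ne y$, fix $y'\sim y$ with $d(x,y')=d(x,y)-1$. Replace each transition to $(a,y')$ with $d(a,y')\ge d(x,y)$ by two transitions, to $(a,y)$ and to $(x,y')$, each at the same rate. This preserves the marginals and does not increase the drift. Now every jump of $Y$ to $y'$ decreases $D$. ∎

In particular, $P_t$ does not increase Lipschitz constants. Let $\varphi$ be $k$-Lipschitz with $k\le1$. The exponential martingale
$$Z=\exp\Big(\varphi(X_s)-P_s\varphi(X_0)-\int_0^s\Psi(P_{s-r}\varphi)(X_r)\,dr\Big)\tag{4.1}$$
has mean one, and $0\le\Psi(P_{s-r}\varphi)\le k^2$. Hence
$$P_s\varphi\le S_s\varphi\le P_s\varphi+k^2s.\tag{4.2}$$

The next lemma uses coupling by change of measure, an idea of Arnaudon, Thalmaier and Wang [ATW].

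**Lemma 4.2.** *Let $0\le f\le1$, $1\le N\le s$ and $d(x,y)^2\le Ns$. If $P_sf(x)\ge e^{-N}$, then $P_sf(y)\ge e^{-C_1N}$.*

*Proof.* Put $\theta=\sqrt{N/s}\le1$ and $b=26\theta$. Off the diagonal, add to the coupling a transition at rate $b$ in which only $Y$ moves, to the neighbour $y'$ fixed above. Call the resulting law $\mathbb Q$. Under $\mathbb Q$, $X$ is still an $L$-chain.

Off the diagonal, the generator applied to $e^{\theta D}$ is at most
$$\big(10\theta^2-b(1-e^{-\theta})\big)e^{\theta D}\le-3\theta^2e^{\theta D}.$$
So $\mathbb Q(\tau>s)\le e^{\theta d(x,y)-3N}\le e^{-2N}$. It follows that $\mathbb E_{\mathbb Q}f(Y_s)\ge\frac12e^{-N}$.

Before $\tau$, the total rate of the jump of $Y$ to $y'$ is $q+b$, where $q=P(Y,y')\ge\alpha$. Multiply the rates of all transitions containing this jump by $q/(q+b)$. Under the new law, $Y$ is an $L$-chain. The density of this law with respect to $\mathbb Q$ is
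$$Z'=e^{b(\tau\wedge s)}\prod\frac q{q+b},$$
where the product runs over those jumps up to time $\tau\wedge s$.

The variable $(Z')^{-1}\exp(-\int_0^{\tau\wedge s}b^2/q\,dr)$ is also an exponential martingale under $\mathbb Q$, with mean one. So $\mathbb E_{\mathbb Q}(Z')^{-1}\le e^{b^2s/\alpha}$. By Cauchy–Schwarz,
$$\tfrac14e^{-2N}\le\mathbb E_{\mathbb Q}\big[Z'f(Y_s)^2\big]\;\mathbb E_{\mathbb Q}(Z')^{-1}\le P_sf(y)\,e^{676N/\alpha}.\qquad∎$$

Let $\mathcal C(k,a)$ be the class of functions $v$ with
$$v(x)-v(y)\le a+k\,d(x,y)\qquad(x,y\in V).$$
For such $v$, the envelope $\varphi(x)=\sup_z\,(v(z)-k\,d(x,z))$ is $k$-Lipschitz, and $\varphi-a\le v\le\varphi$. For $k\le1$, (4.2) gives
$$-a\le S_sv-P_s\varphi\le k^2s,\qquad\text{so}\qquad S_sv\in\mathcal C(k,a+k^2s).\tag{4.3}$$

We next reduce the additive error $a$ at the price of a larger slope $k$. This resembles the oscillation decay used for Hamilton–Jacobi equations in [CS]. Put $\varepsilon=1/(16C_1+4)$.

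**Lemma 4.3.** *Let $v\in\mathcal C(k,a)$ with $0<k\le\frac14$.*

*(a) If $a\ge1/\varepsilon$ and $s=\varepsilon a/k^2$, then $S_sv\in\mathcal C(4k,(1-2\varepsilon)a)$.*

*(b) If $a\le1/\varepsilon$ and $s=1/k^2$, then $S_sv$ is $Ck$-Lipschitz.*

*Proof.* Let $\varphi$ be the envelope of $v$.

(a) Put $N=\varepsilon a=k^2s$, $g=v-\varphi\le0$ and $G=S_sv-P_s\varphi$. By (4.3), $-a\le G\le N$. Cauchy–Schwarz and (4.2), applied to $2\varphi$ and to $-\varphi$, give
$$e^{2G}\le e^{4N}P_se^{2g},\qquad(P_se^{g/2})^2\le P_se^v\,P_se^{-\varphi}\le e^{G+N}.$$

Suppose $d(x,y)\le N/k$. If $G(x)<-2N$, then $G(x)-G(y)\le a-2N$. Otherwise $P_se^{2g}(x)\ge e^{-8N}$. Lemma 4.2, with $8N$ in place of $N$, then gives
$$P_se^{g/2}(y)\ge P_se^{2g}(y)\ge e^{-8C_1N}.$$
Hence $G(y)\ge-(16C_1+1)N$, and again $G(x)-G(y)\le(16C_1+2)N=a-2N$.

If $d(x,y)>N/k$, then $G(x)-G(y)\le a+N\le a-2N+3k\,d(x,y)$. Adding the $k$-Lipschitz function $P_s\varphi$ proves (a).

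(b) Start the coupling of Lemma 4.1 from $x\sim y$, and let $\mathbb Q$ have the density $Z$ in (4.1). Then
$$P_se^v(x)-P_se^v(y)\le\mathbb E\big[e^{\varphi(X_s)};\tau>s\big]\le e^{P_s\varphi(x)+1}\,\mathbb Q(\tau>s).$$
Also $P_se^v(y)\ge e^{P_s\varphi(x)-1-1/\varepsilon}$ by (4.3). So it suffices to prove $\mathbb Q(\tau>s)\le Ck$.

Under $\mathbb Q$, every jump rate is multiplied by a factor in $[e^{-k},e^k]$. Before $\tau$, the distance $D$ therefore has drift at most $8k$ and jumps downward at rate at least $\alpha/e$.

Let $\omega(D)=1-e^{-\kappa D}$, where $\kappa$ is a large constant multiple of $k$. We have $1-e^{-z}\le z$ for all $z$, and $1-e^{-z}\le z-z^2/2$ for $z\le0$. Hence before $\tau$ the drift of $\omega(D)$ is at most
$$e^{-\kappa D}\Big(8k\kappa-\frac{\alpha\kappa^2}{2e}\Big)\le-k^2\big(1-\omega(D)\big).$$
Since $\omega(D_0)\le\kappa$, this gives
$$\mathbb E_{\mathbb Q}\,\omega(D_r)\le\kappa\quad(r\le s),\qquad k^2\int_0^s\mathbb E_{\mathbb Q}\big[1-\omega(D_r);\tau>r\big]\,dr\le\kappa.$$
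As $s=1/k^2$, we get $s\,\mathbb Q(\tau>s)\le\int_0^s\mathbb Q(\tau>r)\,dr\le2\kappa s$. ∎

**Proposition 4.4.** *There are $C_2,\beta\ge1$ with the following property. If $a\ge1$, $v\in\mathcal C(\sqrt{a/t},a)$ and $\ell:=C_2a^\beta/\sqrt t\le1$, then $S_tv$ is $\ell$-Lipschitz.*

*Proof.* Put $a_j=2a(1-2\varepsilon)^j$ and $k_j=2\cdot4^j\sqrt{a/t}$. Let $J$ be the first index with $a_J\le1/\varepsilon$. Then $J\le C\log(2a)$, so $k_J\le Ca^\beta/\sqrt t$ for a suitable $\beta$. In particular $k_J\le\frac14$ if $C_2$ is large.

Starting in $\mathcal C(k_0,a_0)$, apply Lemma 4.3(a) $J$ times and then Lemma 4.3(b). This produces a $Ck_J$-Lipschitz function, and takes the total time
$$T=\sum_{j<J}\frac{\varepsilon a_j}{k_j^2}+\frac1{k_J^2}\le\varepsilon t+\frac t4\le t.$$
By (4.3), $S_{t-T}v\in\mathcal C(k_0,a_0)$, so we may start from this function. ∎

## 5. A heat kernel lower bound

**Proposition 5.1.** *For all $t>0$ and $x,y\in V$,*
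$$-\log P_t(x,y)\le C_3\Big(\log(2+t)+\frac{d(x,y)^2}t\Big).\tag{5.1}$$

The proof passes through an entropy bound, as [DLZ] do in the Bakry–Émery case.

*Proof. Step 1: relative entropy between neighbours.* Let $t\ge1$ and $x\sim y$. Put $\mu=P_t(x,\cdot)$ and $\rho=P_t(y,\cdot)/\mu$.

For $0<\lambda\le\sqrt t$, let $A$ be either of the sets $\{\pm(\rho-1)>\lambda/\sqrt t\}$, and suppose $q=\mu(A)>0$. Apply Proposition 4.4 to $v=\log(q+\mathbf 1_A)$ with $a=\log(e/q)$. Either $\ell>1$, or
$$q\lambda/\sqrt t\le|P_t(y,A)-q|\le2q(e^\ell-1)\le4q\ell.$$
In both cases $\lambda\le4C_2\log^\beta(e/q)$. Thus
$$\mu\big(\sqrt t\,|\rho-1|>\lambda\big)\le Ce^{-c\lambda^{1/\beta}}\qquad(0<\lambda\le\sqrt t).$$

Realise $X_t$ by a Poisson number $\mathcal N_t$ of $P$-steps. Then
$$\alpha P_t(y,z)\le(PP_t)(x,z)=\mathbb E_x[\mathcal N_t/t;\,X_t=z].$$
By Jensen's inequality, $\mathbb E_\mu\rho^4\le C$. Integrate the tail bound on $\{|\rho-1|\le1\}$, and use Cauchy–Schwarz on the complement. This gives
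$$\mathbb E_\mu[\rho\log\rho]\le\mathbb E_\mu(\rho-1)^2\le C/t.$$

*Step 2: entropy.* Let $\mathcal H_t(x)=-\sum_zP_t(x,z)\log P_t(x,z)$. Bounded degree gives $\mathcal H_1\le C$. Apply Duhamel's formula to each summand and sum the resulting nonnegative terms:
$$\mathcal H_t=P_{t-1}\mathcal H_1+\int_1^tP_{t-r}\mathcal I_r\,dr,\qquad\mathcal I_r(x)=\sum_{y,z}P(x,y)P_r(y,z)\log\frac{P_r(y,z)}{P_r(x,z)}.$$
By Step 1, $\mathcal I_r\le C/r$. So $\mathcal H_t\le C\log(2+t)$ for $t\ge1$.

*Step 3: the lower bound.* Write $d=d(x,y)$. Suppose first that $s=t/2\ge\max(1,d)$. By Markov's inequality, the set
$$A=\{z:P_s(y,z)\ge e^{-2\mathcal H_s(y)}\}$$
has $P_s(y,A)\ge\frac12$. Lemma 4.2 with $N=\max(1,d^2/s)$ gives $P_s(x,A)\ge e^{-C_1N}$. By reversibility,
$$P_t(x,y)\ge\sum_{z\in A}P_s(x,z)P_s(z,y)\ge\alpha\,e^{-2\mathcal H_s(y)-C_1N}.$$

In the remaining case $t\le2+4d^2/t$. Following a single geodesic gives
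$$P_t(x,y)\ge e^{-t}\frac{(\alpha t)^d}{d!}\ge e^{-t-d^2/(\alpha t)}.\qquad∎$$

Summing the bound (5.1) on $P_t(x,y)$ over $y\in B(x,\sqrt t)$ shows that $|B(x,r)|\le(2+r)^C$. For bounded-degree graphs this is the theorem of [PG1, PG2], and I do not claim it as new. Together with (1.4), it gives the displacement bound in Theorem B for $t\ge1$. For $t\le1$ use $\mathbb E_x\,d(x,X_t)\le t$.

## 6. Proof of Theorem B

We first treat the heat kernel. Fix $o\in V$ and put
$$u(t,x)=\alpha P_t(x,o),\qquad g=-\log u,\qquad w=\partial_t\log u.$$
By (H), $g(\cdot,x)$ exceeds the function $h$ of Theorem C by a nonnegative constant. So $g$ satisfies (1.3) and (3.1).

Fix $(t,x)$, and write $d=d(x,o)$ and $\Lambda=\log(2+t)$. The series $P_t(x,o)=e^{-t}\sum_{n\ge d}t^nP^n(x,o)/n!$ gives
$$w\ge d/t-1.\tag{6.1}$$

### Step 1. The time derivative

We claim that
$$t\,w\ge c\,d^2/t-C\Lambda\qquad\text{if }d\le2t.\tag{6.2}$$
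The idea is to show that $\log u$ increases over a time interval of length comparable to $t$. Theorem C then converts this into a pointwise bound.

Fix $A\ge e^2$ with $\operatorname{arsinh}(2A)\ge4(C_3+1)$. For all $s>0$ and all $y,z$ at distance $r$,
$$\log\frac{P_{As}(y,z)}{P_s(y,z)}\ge c\min(r^2/s,\,r)-C\log(2+s).\tag{6.3}$$
If $r\le2As$, this follows from (1.4) and (5.1), because concavity of $\operatorname{arsinh}$ gives
$$\frac r2\operatorname{arsinh}\frac rs\ge(C_3+1)\frac{r^2}{As}.$$
If $r>2As$, integrate (6.1) from $s$ to $As$. The left side of (6.3) is then at least $\frac r2\log A$.

Let $n\ge2A$ be an integer. Put $s=t/(n-1+A)$ and $T=(A-1)s$. Then $t-T=ns$ and $T\le At/n\le t/2$.

Expand $P_{ns}(x,o)$ as a sum of products of $n$ factors $P_s$. In each product, some factor joins points at distance at least $d/n$. Replace that factor by $P_{As}$ using (6.3), and sum over its $n$ possible positions. Since $d\le2t$, we obtain
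$$g(t-T,x)-g(t,x)\ge\frac{c\,d^2}{nt}-C\Lambda-\log n.$$

For $r\in[t/2,t]$, (1.3), (3.1) and (5.1) give $r^2\partial_r^2g\le2g\le C(\Lambda+d^2/t)$. By Taylor's formula,
$$g(t-T,x)-g(t,x)\le Tw+\frac{CA^2}{n^2}\Big(\Lambda+\frac{d^2}t\Big).$$
The constants in the last two displays do not depend on $n$. Fixing $n$ large proves (6.2).

### Step 2. A crude gradient bound

Put $H=g(t,x)+\Lambda$. Let $y\sim x$, and suppose $\zeta=g(t,y)-g(t,x)>0$. The heat equation at $y$ and (3.1) give
$$\alpha e^\zeta\le1+w(t,y)\le1+\frac{g(t,x)+\zeta}t\le2e^{\zeta/2}\Big(1+\frac{g(t,x)+1}t\Big).$$
So $\zeta\le C\log(2+H/t)$. Since $\Psi(\log u)=w+Lg$ and $w\le g/t$, at $(t,x)$ we have
$$\Psi(\log u)\le w+C\log(2+H/t)\le C(1+H/t).\tag{6.4}$$

### Step 3. The refined gradient bound

With $\gamma=2\beta-1$, we claim that
$$\Psi(\log u)(t,x)\le C\Lambda^\gamma H/t.\tag{6.5}$$
Put $s=t\Lambda/(2H)\le t/2$, $t'=t-s$ and $\hat g=\min(g,H)$. Let $y\ne z$ and $r>0$. By (3.1),
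$$\hat g(t'+r,y)\ge\hat g(t',y)-2rH/t.$$
Also $u(t'+r,y)\ge P_r(y,z)\,u(t',z)$. With (5.1), these two facts give
$$\hat g(t',y)-\hat g(t',z)\le\frac{2rH}t+C\log(2+r)+\frac{C\,d(y,z)^2}r.$$
Choose $r=d(y,z)\sqrt{t/H}$. Since $2+r\le(2+t/H)\big(1+d(y,z)\sqrt{H/t}\big)$, the right side is at most $C\Lambda+C\,d(y,z)\sqrt{H/t}$.

The function $v=\log(u(t',\cdot)+e^{-H})$ differs from $-\hat g(t',\cdot)$ by at most $\log2$. So $v\in\mathcal C(\sqrt{a/s},a)$ with $a=C\Lambda\ge1$. Moreover,
$$S_sv=\log\big(u(t,\cdot)+e^{-H}\big).$$
Let $\ell=C_2a^\beta/\sqrt s$, so that $\ell^2=C\Lambda^\gamma H/t$.

If $\ell>\frac18$, then (6.5) follows from (6.4). If $\ell\le\frac18$, then Proposition 4.4 and $e^{-H}\le u(t,x)$ give
$$\Big|\frac{u(t,y)}{u(t,x)}-1\Big|\le4\ell\le\frac12\qquad(y\sim x).$$
Hence $\Psi(\log u)(t,x)\le16\ell^2$, which proves (6.5).

### Step 4. Conclusion

If $d\le2t$, then (1.1) for the heat kernel follows from (6.2), (6.5) and the bound $H\le C(\Lambda+d^2/t)$ given by (5.1).

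If $d>2t$, then $w\ge d/(2t)>1$ by (6.1), and $H/t\le Cd^2/t^2$. So (6.4) gives $\Psi(\log u)\le Cw$, and (1.1) holds again.

Now let $u$ be any positive solution. The function $U=e^tu$ satisfies $\partial_t^jU=P^jU\ge0$ for all $j$. By Bernstein's theorem on absolutely monotone functions, its Taylor series at $s>0$ converges to it for all $t>s$. That is,
$$u(t,\cdot)=\sum_oP_{t-s}(\cdot,o)\,u(s,o).$$
The expression
$$u(x)\,\Psi(\log u)(x)=\sum_yP(x,y)\Big(u(y)-u(x)+u(x)\log\frac{u(x)}{u(y)}\Big)$$
is convex and 1-homogeneous in $u$, hence subadditive. So (1.1), multiplied by $u$, passes to this sum, with $t-s$ in place of $t$ in the coefficients. Letting $s\downarrow0$ proves (1.1).

Finally we integrate, as in [DKZ, KZ, DLZ]. Put $\Lambda=\log(2+t_2)$ and $F=\log u+C\Lambda\log t$. On $(0,t_2]$, (1.1) shows that $F$ is nondecreasing in $t$ and that
$$\partial_tF(t,y)\ge c\Lambda^{-\gamma}\big(F(t,x)-F(t,y)\big)_+^2\qquad(x\sim y).$$
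For $r\ge s$, the function $G(r)=F(s,x)-F(r,y)$ therefore satisfies $G'\le-c\Lambda^{-\gamma}G_+^2$. Hence $G(r)\le C\Lambda^\gamma/(r-s)$. Summing along a geodesic with equal time steps gives (1.2). ∎

**Remark.** Consider the reaction–diffusion system $\partial_tu=\Delta u+Lu$ on $\mathbb R^n\times V$ studied in [KZ]. Its heat kernel is a product, and $|\nabla u|^2/u$ is also subadditive. So under the hypotheses of Theorem B, the semigroup solution with bounded, nonnegative, nonzero initial data satisfies
$$|\nabla\log u|^2+\frac{c\,\Psi(\log u)}{\log^\gamma(2+t)}-\partial_t\log u\le\frac n{2t}+\frac{C\log(2+t)}t.$$
The constants do not depend on the number of species, which may be infinite.
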